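\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\G}{{\mathfrak G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\PGSp}{{\rm PGSp}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GSO}{{\rm GSO}}
\newcommand{\Fr}{{\rm Frob}}
\newcommand{\sgn}{{\rm sgn}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\title{Galois Representations Attached to\\ Quasi-regular Cusp Forms on GL$(4)$}
\author{Claude}
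\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Let $F$ be a totally real number field with absolute Galois group $\G_F$, and let $\pi$ be a cuspidal automorphic representation of $\GL_4(\A_F)$, algebraic in the sense of Clozel (\cite{Cl}). At a real place $v$, write $\sigma_v$ for the representation of the Weil group $W_\R$ attached to $\pi_v$. Following Ramakrishnan (\cite{Ra}), call $\pi$ {\it quasi-regular} when no $\sigma_v$ has a repeated irreducible constituent. It is {\it regular} when this remains true after restriction to $\C^*$.

In \cite{Ra}, Ramakrishnan studied the parity and the decomposition of the $p$-adic Galois representations of quasi-regular forms. Their existence, which Clozel conjectured, is a hypothesis there. For regular $\pi$ they were constructed by Harris, Lan, Taylor and Thorne (\cite{HLTT}) and by Scholze (\cite{Sch}). Both constructions start from the cohomology of the locally symmetric spaces of GL$(n)$, where a non-regular $\pi$ does not occur. Our first aim is to construct the representations in all the remaining cases.

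For an integer $m\geq0$, let $I(m)$ be the representation of $W_\R$ induced from $z\mapsto(z/\bar z)^m$, so that $I(0)=1\oplus\sgn$. If $\pi$ is quasi-regular and not regular, some $\sigma_v$ contains two characters. By the purity lemma of \cite{Cl}, a twist of $\pi$ by a power of $|\det|$ then satisfies
$$
\sigma_v\,\simeq\,I(\alpha_v)\oplus I(\beta_v),\qquad \alpha_v>\beta_v\geq0,\qquad\text{at every real place }v.\leqno(\ast)
$$
The non-regular places are those with $\beta_v=0$; there the conjectural motive of $\pi$ has Hodge numbers $(1,2,1)$. Under $(\ast)$, the central character $\omega$ of $\pi$ is trivial at infinity, hence of finite order. We write $A_v\in\GL_4(\C)$ for the Satake parameter of an unramified $\pi_v$, and $\Fr_v$ for a geometric Frobenius element.

\begin{thm}
Let $F$ be totally real and let $\pi$ be a cuspidal automorphic representation of $\GL_4(\A_F)$ satisfying $(\ast)$. For every prime $p$ and every $\iota:\C\simeq\Qp$, there is a continuous semisimple representation $\rho=\rho_{\pi,\iota}:\G_F\to\GL_4(\Qp)$ such that:
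\begin{enumerate}
\item[{\rm(a)}] if $v\nmid p$ and $\pi_v$ is unramified, then $\rho$ is unramified at $v$ and
$$\det(X-\rho(\Fr_v))=\iota\det(X-A_v);$$
\item[{\rm(b)}] $\tr\rho(c)=0$ for every complex conjugation $c$;
\item[{\rm(c)}] for each real place $v$, the Hodge--Tate--Sen weights of $\rho$ at the embedding $\iota\circ v$ are $\alpha_v,\beta_v,-\beta_v,-\alpha_v$.
\end{enumerate}
\end{thm}

There is no hypothesis of self-duality, and none on $p$ or on the ramification of $\pi$. Galois representations in non-regular weight go back to Deligne and Serre (\cite{DS}), and were obtained for Siegel and Hilbert forms by Taylor (\cite{T1}) and Jarvis (\cite{Ja}). The most general results are those of Boxer (\cite{Bo}), Goldring--Koskivirta (\cite{GK}) and Pilloni--Stroh (\cite{PS}); see \cite{FP}, \S9 for their formulation on GL$(n)$. All of them concern forms that are self-dual or conjugate self-dual up to twist. As far as we know, Theorem A is the first construction for forms that are {\it neither regular nor polarizable}, apart from those that come from smaller groups by induction.

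We next determine how $\rho$ decomposes.

\begin{thm}
Let $\pi$ and $\rho$ be as in Theorem A, with $p$ arbitrary.
\begin{enumerate}
\item[{\rm(a)}] $\rho$ has no constituent of dimension $1$. If $\pi$ is not essentially self-dual, then $\rho$ is irreducible.
\item[{\rm(b)}] If $\pi$ is not essentially self-dual and has no non-trivial self-twist, then the Zariski closure of $\rho(\G_F)$ contains $\SL_4$.
\end{enumerate}
\end{thm}

For regular $\pi$ this is due to Shavali (\cite{Sha}), after Ramakrishnan (\cite{Ra}) and Calegari--Gee (\cite{CaG}). The proof in section 5 does not use regularity.

\begin{thm}
Let $\pi$ be as in Theorem A. There is a number field containing the coefficients of $\det(X-A_v)$ for all the places $v$ at which $\pi$ is unramified. Hence the $\rho_{\pi,\iota}$ form a compatible system in the sense of Serre.
\end{thm}

Rationality results of this kind for self-dual forms go back to Blasius, Harris and Ramakrishnan (\cite{BHR}).

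One caveat applies to all three theorems. In section 3 we quote the spin lifting of Chenevier and Gan (\cite{ChG}). It rests on the work of Arthur (\cite{Ar}) and Xu (\cite{Xu}), and so, as its authors point out, it is subject to the twisted weighted fundamental lemma. Our theorems inherit this dependence. The general results in the polarizable non-regular case rely on the endoscopic classification in the same way (see \cite{BP}, \S6.11).

The proof of Theorem A starts from the following observation. The exterior square of $\pi$, which is also the main tool of \cite{Ra}, satisfies
$$
\Lambda^2\sigma_v\oplus1\,\simeq\,I(\alpha_v+\beta_v)\oplus I(\alpha_v-\beta_v)\oplus I(0)\oplus\sgn .
$$
This is the parameter of a {\it non-degenerate} limit of discrete series of $\Sp_6(\R)$, even when $\beta_v=0$. The exterior square alone is not enough, since it determines $A_v$ only up to sign and duality. But $\SL_4={\rm Spin}_6$ embeds in ${\rm Spin}_7$, the dual group of $\PGSp_6$, and the spin representation restricts to the sum of the standard representation and its dual. So if $\pi\otimes\chi$ has trivial central character, a theta lift places it in the coherent cohomology of a Hilbert--Siegel variety of genus $3$, with spin parameter $(\pi\otimes\chi)\boxplus(\pi\otimes\chi)^\vee$. We deform this class to regular weight by the higher Coleman theory of Boxer and Pilloni (\cite{BP}), apply the spin lifting there, and pass to the limit. This gives an $8$-dimensional representation, from which $\rho$ is extracted by varying $\chi$.

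The plan of combining a theta lift, congruences and a family of twists is that of Harris--Soudry--Taylor and Taylor (\cite{HST}, \cite{T2}) for GL$(2)$ over imaginary quadratic fields, with $({\rm GO}_4,\GSp_4)$ replaced by $({\rm GO}_6,\GSp_6)$. We do not prove that the Sen operator of $\rho$ is semisimple when $\beta_v=0$, nor that $\rho$ is irreducible when $\pi$ is essentially self-dual.

\section{Reductions}

Fix $p$ and $\iota$, and omit $\iota$ from the notation until section 6. Idele class characters of finite order are also viewed as Galois characters. Let $S(\pi)$ be the set of finite places that divide $p$ or at which $\pi$ is ramified. For $v\notin S(\pi)$ put
$$
a_v=\tr A_v,\qquad a_v^*=\tr A_v^{-1}.
$$
A continuous semisimple representation $\rho$ of $\G_F$ over $\Qp$, of any finite dimension, {\it matches} $\pi$ if it is unramified outside $S(\pi)$ and $\tr\rho(\Fr_v)=a_v$ for all $v\notin S(\pi)$.

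We use the Grunwald--Wang theorem (\cite{AT}, Chapter X) in the following form. If $m$ is a prime or $m=4$, then characters of order dividing $m$, given at finitely many places, are the local components of an idele class character of order dividing $m$. The special case of that theorem requires $8\mid m$ and does not arise.

Call $E/F$ {\it admissible} if it is totally real, cyclic of prime degree, and ramified at some place outside $S(\pi)$. Looking at that place, we see that $\pi$ has no self-twist by a non-trivial character of ${\rm Gal}(E/F)$. So the base change $\pi_E$ is cuspidal (\cite{AC}), and it satisfies $(\ast)$. For every prime $\ell$ there are admissible extensions of degree $\ell$ with prescribed completions, trivial or cyclic of degree $\ell$, at finitely many finite places.

\begin{lem}\label{traces}
Suppose that every cuspidal $\pi$ satisfying $(\ast)$, over every totally real field, has a matching representation $\rho$. Then $\dim\rho=4$, and part (a) of Theorem A holds.
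\end{lem}

\begin{proof}
Let $v\notin S(\pi)$ and $m\geq1$. Take a tower $F'/F$ of admissible extensions, of total degree $m$, in which $v$ is inert. The representation matching $\pi_{F'}$ has the same trace as $\rho|_{\G_{F'}}$ at almost all the primes of degree one over $F$, so the two are isomorphic by Tchebotarev. At the place above $v$ this gives $\tr\rho(\Fr_v)^m=\tr A_v^m$. As $m$ is arbitrary, the invertible matrices $\rho(\Fr_v)$ and $A_v$ have the same eigenvalues, with multiplicity.
\end{proof}

The next lemma is a variant of the usual patching argument (see \cite{So}).

\begin{lem}\label{descent}
Suppose that for every finite set $T$ of finite places outside $S(\pi)$ there is an admissible $E/F$, split at $T$, such that $\pi_E$ has a matching representation $\rho_E$. Then $\pi$ has a matching representation.
\end{lem}

\begin{proof}
Fix one such extension $E_1$, with representation $\rho_1$, and let $\mathcal A$ be the algebra spanned by $\rho_1(\G_{E_1})$. Choose a finite set $T_0$ of places outside $S(\pi)$ which contains a place inert in $E_1$, and such that the images of the Frobenius elements of $\G_{E_1}$ above $T_0$ span $\mathcal A$.

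Let $T\supset T_0$, and let $E$ be as in the hypothesis. Then $E\neq E_1$, so $\G_F=\G_{E_1}\G_E$. The group $N=\G_{E_1}\cap\G_E$ contains the Frobenius elements just mentioned, so $\rho_1(N)$ spans $\mathcal A$. Comparing traces at primes of degree one over $F$ shows that $\rho_1$ is isomorphic to its $\G_F$-conjugates, and that $\rho_1|_N\simeq\rho_E|_N$. Identify the two spaces so that $\rho_1|_N=\rho_E|_N$.

Let $h\in\G_E$, and choose $P$ with $P\rho_1(g)P^{-1}=\rho_1(hgh^{-1})$ for all $g\in\G_{E_1}$. Then $P^{-1}\rho_E(h)$ commutes with $\rho_1(N)$, hence with $\mathcal A$. So $\rho_E(h)$ has the same intertwining property as $P$, and
$$
\rho_T(gh)=\rho_1(g)\rho_E(h)\qquad(g\in\G_{E_1},\ h\in\G_E)
$$
defines a representation of $\G_F$ extending both $\rho_1$ and $\rho_E$. It is unramified with trace $a_v$ at each $v\in T$, because $v$ splits in $E$.

Every $\rho_T$ is a summand of the semisimple representation ${\rm Ind}_{E_1}^F\rho_1$, which has finitely many summands up to isomorphism. As $T$ runs through an increasing sequence exhausting the places outside $S(\pi)$, one summand occurs infinitely often. It matches $\pi$.
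\end{proof}

Call $\pi$ {\it semistable} if $\pi_v$ is a subquotient of an unramified principal series at every finite place $v$.

\begin{lem}\label{semistable}
If matching representations exist for all semistable $\pi$ satisfying $(\ast)$, over all totally real fields, then they exist for all $\pi$ satisfying $(\ast)$. Moreover, every such $\pi$ becomes semistable over a tower of admissible extensions.
\end{lem}

\begin{proof}
Local Galois groups are solvable. So there are primes $\ell_1,\dots,\ell_r$ and, for each finite $v$, a tower $F_v=L_{v,0}\subset\dots\subset L_{v,r}$ whose $i$-th step is trivial or cyclic of degree $\ell_i$, such that $\pi_v$ becomes a subquotient of an unramified principal series over $L_{v,r}$. We take the trivial tower for $v\notin S(\pi)$, and argue by induction on $r$. Given $T$, choose an admissible $E/F$ of degree $\ell_1$, split at $T$, with completion $L_{v,1}$ at each $v\in S(\pi)$. The sequence $\ell_2,\dots,\ell_r$ then serves for $\pi_E$, and Lemma \ref{descent} applies.
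\end{proof}

For semistable $\pi$, let $X(\pi)$ be the set of idele class characters $\chi$ such that $\chi^4\omega=1$ and $\chi^2$ is ramified at some place outside $S(\pi)$. They have finite order.

\begin{lem}\label{root}
If $\pi$ is semistable and $v\notin S(\pi)$, then $X(\pi)$ contains a character unramified at $v$.
\end{lem}

\begin{proof}
Let $x$ be an idele with $x^4\in F^*$. Then $x^4$ is a fourth power everywhere locally, so $x^4=y^4$ with $y\in F^*$ (\cite{AT}, Chapter X). The components of $x/y$ are roots of unity. As $\omega$ is unramified everywhere and trivial at infinity, $\omega(x)=1$. Thus $\omega$ kills the $4$-torsion of the idele class group, and so $\omega^{-1}=\chi^4$ for some character $\chi$.

The restriction of $\chi$ to each local unit group has order dividing $4$. Multiplying by a character of order dividing $4$, we can make it trivial at $v$, and of order $4$ at another place $u\notin S(\pi)$ whose norm is $1$ modulo $4$.
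\end{proof}

\section{A cusp form on PGSp$(6)$}

In this section and the next, $\tau$ is a cuspidal automorphic representation of $\GL_4(\A_F)$ with {\it trivial central character}, satisfying $(\ast)$ and the following:
\begin{enumerate}
\item[(i)] for $v\mid p$, $\tau_v$ is a subquotient of a principal series;
\item[(ii)] for some finite place $u$, $\tau_u$ is the twist of an unramified representation by a character whose square is ramified.
\end{enumerate}
Since $I(m)\otimes\sgn\simeq I(m)$, we may take $\tau=\pi\otimes\chi$ with $\pi$ semistable and $\chi\in X(\pi)$. Write $B_v$ for the Satake parameter of an unramified $\tau_v$, and put
$$
t_v=\tr B_v+\tr B_v^{-1}.
$$
At a finite place $v$, let $\cO_v$ be the ring of integers, $\varpi_v$ a uniformizer and $q_v$ the norm. Let $T_v$ be the Hecke operator of the double coset of $\diag(1,1,1,\varpi_v,\varpi_v,\varpi_v)$ under $K_v=\GSp_6(\cO_v)$. On an unramified representation of $\PGSp_6(F_v)$ with Satake parameter $s\in{\rm Spin}_7(\C)$, its eigenvalue is $q_v^3\tr{\rm spin}(s)$.

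Fix a non-trivial character $\psi$ of $\A_F/F$, and a finite set $S\supset S(\tau)$ of finite places outside which $\psi_v$ has conductor $\cO_v$.

\begin{prop}\label{theta}
There is a cuspidal automorphic representation $\Sigma$ of $\PGSp_6(\A_F)$ such that:
\begin{enumerate}
\item[{\rm(a)}] for finite $v\notin S$, $\Sigma_v$ is unramified and the eigenvalue of $T_v$ is $q_v^3t_v$;
\item[{\rm(b)}] for $v\mid p$, the Jacquet module of $\Sigma_v$ along a Borel subgroup is non-zero;
\item[{\rm(c)}] for real $v$, the restriction of $\Sigma_v$ to $\Sp_6(\R)$ contains a non-degenerate limit of discrete series with infinitesimal character $(\alpha_v+\beta_v,\,\alpha_v-\beta_v,\,0)$.
\end{enumerate}
\end{prop}

Let $V=\Lambda^2F^4$, with its Pl\"ucker quadratic form $Q$, and put $(x,y)=Q(x+y)-Q(x)-Q(y)$. Up to signs, the standard basis can be labelled $e_{\pm1},e_{\pm2},e_{\pm3}$ so that
$$
Q\Big(\sum c_ie_i\Big)=c_1c_{-1}+c_2c_{-2}+c_3c_{-3}.
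$$
Put $L_v=\Lambda^2\cO_v^4$. The quotient of $\GSO(V)$ by its center is ${\rm PGL}_4$, so we may view $\tau$ as a space of cusp forms on $\GSO(V)$.

Write $\lambda$ for the similitude characters. The Weil representation $\Omega$ attached to $\psi$, on Schwartz functions on $V^3$, extends to the pairs $(g,h)\in\GSp_6\times{\rm GO}(V)$ with $\lambda(g)=\lambda(h)$ (\cite{HK}). Let $n(b)$, for $b$ symmetric, run over the unipotent radical of the Siegel parabolic. For $g=n(b)\diag(A,\lambda\,{}^tA^{-1})$ and $x=(x_1,x_2,x_3)$,
\begin{equation}\label{weil}
\Omega(g,h)\varphi(x)=\psi(\langle b,x\rangle)\,|\lambda|^{-9/2}\,|\det A|^3\,\varphi(h^{-1}xA),
\end{equation}
where $\langle b,x\rangle=\sum_ib_{ii}Q(x_i)+\sum_{i<j}b_{ij}(x_i,x_j)$. For $f\in\tau$ put
$$
\theta(f,\varphi)(g)=\int_{\SO(V)(F)\backslash\SO(V)(\A_F)}\ \sum_{x\in V^3}\Omega(g,h_1h)\varphi(x)\,f(h_1h)\,dh_1,
$$
where $h\in\GSO(V)(\A_F)$ is any element with $\lambda(h)=\lambda(g)$. At the real places we use $K$-finite data. Then $\theta(f,\varphi)$ is an automorphic form on $\PGSp_6(\A_F)$. Call $(f,\varphi)$ {\it spherical at $v$} if $f$ is fixed by $\GSO(L_v)$ and $\varphi_v$ is the characteristic function of $L_v^3$.

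The non-vanishing of the lift of a generic form is due to Ginzburg, Rallis and Soudry (\cite{GRS}). We recall the computation because we need it for spherical data.

\begin{lem}\label{whittaker}
There is a pair $(f,\varphi)$, spherical at all finite $v\notin S$, such that $\theta(f,\varphi)$ has a non-zero Whittaker coefficient at the identity.
\end{lem}

\begin{proof}
Let $U_3\subset\GL_3$ be the upper triangular unipotent group. We use the character $n(b)\diag(y,{}^ty^{-1})\mapsto\psi(b_{33}+y_{12}+y_{23})$, $y\in U_3$. Integration over $b$ leaves the triples $x$ of mutually orthogonal vectors with $Q(x_1)=Q(x_2)=0$ and $Q(x_3)=1$.

If $x_1,x_2$ are dependent, the $U_3(F)$-orbit of $x$ contains a triple with $x_1=0$ or with $x_2=0$. Its stabilizer contains the root group of $y_{12}$ or of $y_{23}$, on which the character is non-trivial. So these terms contribute nothing.

The other triples form one ${\rm O}(V)(F)$-orbit, by Witt's theorem, that of $x^0=(e_1,e_2,e_3+e_{-3})$. It is a single $\SO(V)(F)$-orbit, because the reflection in $e_3-e_{-3}$ fixes $x^0$. Let $U$ be the standard maximal unipotent subgroup of $\SO(V)$. The rule $nx^0=x^0y(n)$ defines a surjective homomorphism $U\to U_3$, whose kernel $U_0$ is the stabilizer of $x^0$ in $\SO(V)$. The character $\psi(y(n)_{12}+y(n)_{23})$ of $U$ is generic. Let $W_f$ be the corresponding Whittaker function of $f$. On unfolding, the coefficient becomes
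$$
\int_{U_0(\A_F)\backslash\SO(V)(\A_F)}\varphi(h^{-1}x^0)\,W_f(h)\,dh .
$$
Since $\tau$ is generic, we may take $W_f=\prod W_v$ with $W_v(1)=1$ for all $v$, and $W_v$ spherical for finite $v\notin S$. The integral is then a product of local ones.

Let $v\notin S$ be finite, and write $h=ntk$ with $n\in U$, $te_i=s_ie_i$ for $i=1,2,3$, and $k\in\SO(L_v)$. If $\varphi_v(h^{-1}x^0)\ne0$, then $|s_1|,|s_2|\geq1$ and $|s_3|=1$. If $W_v(t)\neq0$, then $|s_1|\le|s_2|\le|s_3|$. So the $s_i$ are units, and then $y(n)\in U_3(\cO_v)$. The local integral is therefore $1$ for the standard measures.

At each remaining place, take $\varphi_v\geq0$ supported close to $x^0$ and positive at $x^0$. The orbit is locally closed, so the local integral is non-zero. At the real places we may then replace $\varphi_v$ by a $K$-finite function, by continuity.
\end{proof}

The next lemma is an instance of Eichler's commutation relation (compare \cite{CL}, \S7.1). It fixes the sign of $t_v$, which the theory for isometry groups does not see.

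\begin{lem}\label{eichler}
If $v\notin S$ and $(f,\varphi)$ is spherical at $v$, then $\theta(f,\varphi)$ is $K_v$-invariant and $T_v\,\theta(f,\varphi)=q_v^3t_v\,\theta(f,\varphi)$.
\end{lem}

\begin{proof}
We drop the index $v$. The invariance holds because $L$ is self-dual and $Q$ is integral on it.

The lattices between $\varpi L$ and $L$ that reduce to maximal totally singular subspaces of $L/\varpi L$ form two families. Each has $1+q+q^2+q^3$ members, permuted transitively by $\SO(L)$. Write these lattices as $h_kL$, with $h_k\in\GSO(V)$ and $\lambda(h_k)=\varpi$. In ${\rm PGL}_4$ the two families give the mutually inverse double cosets of $\diag(\varpi,1,1,1)$ and $\diag(\varpi,\varpi,\varpi,1)$. The corresponding Hecke operators $T^+$ and $T^-$ act on $f$ by $q^{3/2}\tr B$ and $q^{3/2}\tr B^{-1}$.

Fix $h\in\GSO(V)$ with $\lambda(h)=\varpi$, and put $M=hL$ and $h_k'=\varpi^{-1}hh_k\in\SO(V)$. The lattices $h'_kL$ are the preimages of the maximal totally singular subspaces of $\overline V=\varpi^{-1}M/M$, for the reduction of $\varpi Q$.

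The cosets in $T$ are represented by elements $g_i=n(b)\diag(A,\varpi\,{}^tA^{-1})$. Here $A\cO^3$ runs over the lattices between $\varpi\cO^3$ and $\cO^3$. If its index in $\cO^3$ is $q^j$, then $b$ runs over $q^{j(j+1)/2}$ integral symmetric matrices. We claim that
\begin{equation}\label{comm}
\sum_i\Omega(g_i,h)\,{\bf 1}_{L^3}\,=\,q^{3/2}\sum_k{\bf 1}_{(h'_kL)^3}.
\end{equation}
Both sides are supported in $(\varpi^{-1}M)^3$. Both are invariant under the $n(b)$ with $b$ integral, so they vanish at $x$ unless $Q$ is integral on the $\cO$-span of $x$. Take such an $x$. It induces a linear map $\bar x:(\cO/\varpi)^3\to\overline V$ with totally singular image. Let $s$ be the dimension of its kernel.

The number of maximal totally singular subspaces containing the image of $\bar x$ is $\prod_{i=0}^{s-1}(1+q^i)$. On the other hand, $xA\in M^3$ exactly when the subspace $A\cO^3/\varpi\cO^3$, of dimension $d=3-j$, lies in $\ker\bar x$. Also $-3j+j(j+1)/2=-3+d(d-1)/2$. So by \eqref{weil} and the $q$-binomial theorem, the left side of \eqref{comm} takes at $x$ the value
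$$
q^{3/2}\sum_{d=0}^sq^{d(d-1)/2}\binom sd_{\!q}\,=\,q^{3/2}\prod_{i=0}^{s-1}(1+q^i).
$$
This proves the claim.

Insert \eqref{comm} in the integral defining $\theta$, and translate the variable by $h_k'^{-1}$ in the $k$-th term. Since $h_k'^{-1}h=\varpi h_k^{-1}$, we get
$$
T\,\theta(f,\varphi)=q^{3/2}\,\theta(f',\varphi),\qquad f'(y)=\sum_kf(yh_k^{-1}).
$$
As $\varphi$ is $\SO(L)$-invariant, we may replace $f'$ by its average over $\SO(L)$. That average is $(T^-+T^+)f=q^{3/2}t_vf$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{theta}.} We use Kudla's theorem on cuspidal supports (\cite{Ku}, Theorem 2.5), in the following case. Suppose that an irreducible subquotient of the principal series of ${\rm O}(V)(F_v)$ defined by characters $\mu_1,\mu_2,\mu_3$ is paired, by the Weil representation, with an irreducible representation of $\Sp_{2k}(F_v)$. If $k=3$, the latter is a subquotient of the principal series defined by the same characters. If $k<3$, some $\mu_i$ is unramified.

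When $\tau_v$ is a subquotient of a principal series, so is each constituent of its restriction to $\SO(V)(F_v)$. The $\mu_i^{\pm1}$ are then the six products of two of its inducing characters. By (ii), these are all ramified at $u$. So the theta lifts of $\tau|_{\SO(V)}$ to $\Sp_0$, $\Sp_2$ and $\Sp_4$ vanish. By Rallis's computation of constant terms (\cite{Ral}), all the $\theta(f,\varphi)$ are cuspidal.

Their span is thus a direct sum of cuspidal representations. Take $(f,\varphi)$ as in Lemma \ref{whittaker}, and a summand $\Sigma$ in which the projection of $\theta(f,\varphi)$ has a non-zero Whittaker coefficient at the identity. Part (a) follows from Lemma \ref{eichler}.

The restrictions to $\Sp_6(\A_F)$ of the forms in $\Sigma$ contain a globally generic cuspidal representation $\Sigma^0$. It is a summand of the theta lift of $\tau|_{\SO(V)}$, and each $\Sigma^0_v$ is a constituent of $\Sigma_v|_{\Sp_6}$. So (i) and Kudla's theorem give (b). Kudla's theorem also shows that the Satake parameter of $\Sigma_v^0$ is $\Lambda^2B_v\oplus1$ for almost all $v$.

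By \cite{CKPSS}, Theorems 1.1 and 7.2, the generic $\Sigma^0$ has an isobaric lift to $\GL_7$ that is functorial at almost all finite places and at all archimedean ones. By Kim (\cite{Ki}), $\tau$ has an isobaric exterior square lift $\Lambda^2\tau$ with the same properties. By \cite{JS}, the lift of $\Sigma^0$ is $\Lambda^2\tau\boxplus1$. Hence for real $v$ the parameter of $\Sigma_v^0$ is
$$
\Lambda^2\sigma_v\oplus1\,\simeq\,I(a)\oplus I(b)\oplus I(0)\oplus\sgn,\qquad a=\alpha_v+\beta_v,\quad b=\alpha_v-\beta_v>0.
$$
Here we used $\det I(m)=\sgn$. In this parameter, the non-identity component of $W_\R$ acts by inversion on a maximal torus of $\SO_7(\C)$ containing the image of $\C^*$. So its packet consists of limits of discrete series (\cite{KZ}, \cite{She}). These are the non-zero representations $\pi(\xi,C)$, where $\xi$ is a Weyl conjugate of $(a,b,0)$ and $C$ is a chamber whose closure contains $\xi$. Such a representation is non-zero only if no compact $C$-simple root is orthogonal to $\xi$.

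Up to sign, the roots orthogonal to $\xi$ are the long root of the zero coordinate and, if $a=b$, one short root in the other two coordinates. They form a system of type $A_1$ or $A_1\times A_1$. This system is generated by $C$-simple roots, so all its positive roots are $C$-simple, and therefore non-compact. This is the definition of non-degeneracy, and (c) follows.\qed

\section{An eight-dimensional Galois representation}

\begin{prop}\label{eight}
Let $\tau$ be as in section 2. There is a continuous semisimple representation $R:\G_F\to\GL_8(\Qp)$, unramified outside $S(\tau)$, such that
$$
\tr R(\Fr_v)=t_v\qquad\text{for all }v\notin S(\tau).
$$
Every complex conjugation has trace $0$ in $R$. The Hodge--Tate--Sen weights of $R$ at a real place $v$ are $\alpha_v,\beta_v,-\beta_v,-\alpha_v$, each taken twice.
\end{prop}

It is enough to prove this with $S$ in place of $S(\tau)$. Indeed, $R$ is determined by almost all its traces, and any given $v\notin S(\tau)$ can be kept out of $S$ by the choice of $\psi$.

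Let $G={\rm Res}_{F/\Q}\PGSp_6$, with its usual Shimura datum. The datum is of abelian type, and $G_{\Q_p}$ is quasi-split. Let $D$ be the diagonal torus, $W$ the Weyl group, which contains $-1$, and $\delta$ the half sum of the positive roots. An element of $X^*(D)$ is a triple of integers with even sum for each embedding of $F$. After adding auxiliary places to $S$, again avoiding any given $v$, choose a neat level $K^p$ that is hyperspecial outside $S$ and fixes a non-zero vector of $\Sigma$. The {\it interior cohomology of weight $\kappa$} is the image of the coherent cohomology of the subcanonical extension of the automorphic bundle of weight $\kappa$ in that of its canonical extension. We will use three known results.

\medskip

\noindent{\bf I. Coherent cohomology} (Harris \cite{Ha}, \S\S2--3; see also \cite{BHR}). Interior cohomology is finite-dimensional at each level and is defined, with its Hecke action, over a number field. A cuspidal representation whose archimedean components are non-degenerate limits of discrete series contributes to the interior cohomology of some weight $\kappa$, with $W(\kappa+\delta)$ its infinitesimal character. Conversely, every system of Hecke eigenvalues in the interior cohomology of weight $\kappa$ comes from a discrete automorphic representation with that infinitesimal character.

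\medskip

\noindent{\bf II. The interior eigenvariety} (Boxer--Pilloni \cite{BP}, \S6.9, especially Theorem 6.9.6). Suppose that a system of eigenvalues of the $T_v$, $v\notin S$, occurs in the finite slope part of the interior cohomology of weight $\kappa$ and tame level $K^p$. Then there exist
\begin{itemize}
\item a character $\nu\zeta$ of $D(\Z_p)$, with $\zeta$ of finite order, $\nu\in X^*(D)$ and $\nu+\delta\in W(\kappa+\delta)$, and a ball $\mathcal B$ around $\nu\zeta$ in the space of all continuous characters of $D(\Z_p)$;
\item a reduced affinoid $\mathcal U$, finite over $\mathcal B$, each of whose components maps onto $\mathcal B$, and which has a single point $z$ above $\nu\zeta$;
\item power-bounded functions $T_v\in\cO(\mathcal U)$ whose values at $z$ are the given eigenvalues;
\item a nowhere dense Zariski closed subset $\mathcal Z\subset\mathcal B$;
\end{itemize}
with the following property. If $\nu'\in X^*(D)$ is dominant and far enough from the walls, and $\nu'\zeta\in\mathcal B\setminus\mathcal Z$, then the eigenvalues at each point above $\nu'\zeta$ occur in the interior cohomology of a weight $\kappa'$ with $\kappa'+\delta\in W(\nu'+\delta)$.

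This is the local form of their theorem, which holds for all data of abelian type with $G_{\Q_p}$ quasi-split. The space $\mathcal U$ is a neighborhood of $z$ in their equidimensional interior eigenvariety, formed with the commuting prime-to-$p$ operators $T_v$. These operators preserve the integral structures. Outside $\mathcal Z$, the formation of interior cohomology commutes with specialization, and their classicality theorem applies because the slopes are bounded on $\mathcal U$.

\medskip

\noindent{\bf III. The spin lifting} (Chenevier--Gan \cite{ChG}, Theorems 3.8 and 3.10). Let $\Sigma'$ be a cuspidal representation of $\PGSp_6(\A_F)$ whose restriction to $\Sp_6$ has a generic Arthur parameter. There is an automorphic representation $\Pi$ of $\GL_8(\A_F)$ that is unramified at each finite place where $\Sigma'$ is, with Satake parameter the image under spin of that of $\Sigma'$. The infinitesimal characters are related in the same way.

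The last assertion can be read off from the construction. One passes to the generic member of the packet, takes the theta lift to ${\rm PGSO}_8$, pulls back along a triality twist of $\SO_8\to{\rm PGSO}_8$, and transfers to $\GL_8$. Each step is functorial on infinitesimal characters.

\medskip

Call $(x_1,x_2,x_3)\in\Z^3$, with even sum, {\it very regular} if $x_3$, $x_2-x_3$ and $x_1-x_2-x_3$ all exceed $6$. Its eight {\it spin weights} $(\pm x_1\pm x_2\pm x_3)/2$ are then non-zero integers, any two of which differ by more than $6$.

\begin{lem}\label{classical}
Let $\Sigma'$ be a discrete automorphic representation of $\PGSp_6(\A_F)$, unramified outside $S$, whose infinitesimal character is very regular at every real place. There is a continuous semisimple $R':\G_F\to\GL_8(\Qp)$, unramified outside $S$, such that $q_v^3\tr R'(\Fr_v)$ is the eigenvalue of $T_v$ on $\Sigma'$ for all $v\notin S$. Its Hodge--Tate weights are the spin weights of $\Sigma'$, and every complex conjugation has trace $0$.
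\end{lem}

\begin{proof}
By \cite{SR}, the archimedean constituents of $\Sigma'$ are modules $A_{\mathfrak q}(\lambda)$. The infinitesimal character pairs to more than $1$ with every simple coroot, so $\mathfrak q$ is a Borel subalgebra and they are discrete series. Hence $\Sigma'$ is cuspidal (\cite{Wa}). Its Arthur parameter is generic, since a non-trivial $\SL_2$ would force two of $0,\pm x_1,\pm x_2,\pm x_3$ to differ by $1$. So III applies.

Let $\Pi_1,\dots,\Pi_r$ be the cuspidal support of $\Pi$. Each $\Pi_i$ is regular algebraic up to a twist by a power of $|\det|$. By Clozel's purity lemma, there is an integer $w_i$ such that at each real place the infinitesimal character of $\Pi_i$ is a set of spin weights stable under $h\mapsto w_i-h$, and $\Pi_i\otimes|\det|^{-w_i/2}$ is unitary.

The Satake parameters of the unitary $\Sigma'$ are bounded by those of the trivial representation. So their spin eigenvalues have absolute value between $q_v^{-3}$ and $q_v^3$, and $|w_i|\leq6$. Now $-h$ and $w_i-h$ are both spin weights, so $w_i=0$. As $0$ is not a spin weight, $\Pi_i$ has even degree. Since the spin representation is self-dual, $\Pi_i^\vee$ is one of the $\Pi_j$. It has the same infinitesimal character as $\Pi_i$, so $j=i$.

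Thus each $\Pi_i\otimes|\det|^{1/2}$ is regular algebraic and essentially self-dual. Theorem 2.1.1 of \cite{BLGGT} attaches to $\Pi_i$ a Galois representation with the expected Hodge--Tate weights, compatible at every unramified place not dividing $p$. Complex conjugations have trace $0$ on it by \cite{CLH}. Let $R'$ be the direct sum of these representations.
\end{proof}

\noindent{\bf Proof of Proposition \ref{eight}.} By I and Proposition \ref{theta}(c), $\Sigma$ contributes to interior cohomology. It has finite slope by Proposition \ref{theta}(b), since the finite slope part is computed by the Jacquet module. So II applies, with $T_v(z)=q_v^3t_v$. The component of $\nu+\delta$ at a real place $v$ is a Weyl conjugate of $(\alpha_v+\beta_v,\alpha_v-\beta_v,0)$. Its spin weights are $\alpha_v,\beta_v,-\beta_v,-\alpha_v$, each taken twice.

Algebraic characters are Zariski dense in every small ball around the trivial character. So there are $\nu_n\in\nu+p^nX^*(D)$ with $\nu_n\zeta\in\mathcal B\setminus\mathcal Z$ and $\nu_n\zeta\to\nu\zeta$. These properties persist if we add $M_n\cdot(4,2,1)$ to each component of $\nu_n$, with $M_n>0$ sufficiently divisible. We may therefore assume that $\nu_n+\delta$ is very regular at every place and as far from the walls as II requires. Choose $z_n\in\mathcal U$ above $\nu_n\zeta$. By I, II and Lemma \ref{classical}, there are representations $R_n$, unramified outside $S$, with
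$$
\tr R_n(\Fr_v)=q_v^{-3}\,T_v(z_n)\qquad(v\notin S).
$$

The residue fields of the $z_n$ have bounded degree over $\Q_p$, so they all lie in one finite extension, over which we now work. Since $\mathcal U$ is finite over $\mathcal B$ and $z$ is the only point of its fiber, $z_n\to z$. Let $f_1,\dots,f_k$ generate the ideal of $z$. The $T_v$ form a bounded set, because $\mathcal U$ is reduced. By the open mapping theorem, there is a constant $C$, independent of $v$ and $n$, such that
$$
|T_v(z_n)-T_v(z)|\leq C\max_i|f_i(z_n)|.
$$
The $q_v$ are $p$-adic units. So the functions $\tr R_n$ converge uniformly on Frobenius elements, and hence on $\G_F$. The limit is a continuous pseudo-character of dimension $8$, unramified outside $S$. It is the trace of a continuous semisimple representation $R$ (\cite{T1}). Then $\tr R(\Fr_v)=t_v$ for $v\notin S$, and $\tr R(c)=0$.

Finally, let $w\mid p$. The $R_n$ can all be conjugated into $\GL_8(\cO)$, for $\cO$ the ring of integers of one finite extension of $\Q_p$. The space ${\rm Hom}(\G_{F_w},\GL_8(\cO))$ is compact, so a subsequence of the $R_n|_{\G_{F_w}}$ converges. Its limit has the same semisimplification as $R|_{\G_{F_w}}$, hence the same Sen polynomial. The Sen polynomial varies analytically on the framed deformation space (\cite{Sen}). So the weights of $R$ are the $p$-adic limits of the spin weights of $\nu_n+\delta$, which are the spin weights of $\nu+\delta$.\qed

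\section{End of Proof of Theorem A}

Suppose first that $\pi$ is semistable. For $\chi\in X(\pi)$, apply Proposition \ref{eight} to $\tau=\pi\otimes\chi$ and twist the result by $\chi^{-1}$. We obtain a representation $R_\chi$ such that
\begin{equation}\label{Rchi}
\tr R_\chi(\Fr_v)=a_v+\chi(\varpi_v)^{-2}a_v^*
\end{equation}
at every $v\notin S(\pi)$ where $\chi$ is unramified. It is unramified at those places.

\begin{lem}\label{separate}
A semistable $\pi$ satisfying $(\ast)$ has a matching representation.
\end{lem}

\begin{proof}
Fix $\chi\in X(\pi)$, and let $S_1$ be the union of $S(\pi)$ and the set of places where $\chi$ is ramified. Let $T$ be a finite set of finite places outside $S_1$. Choose a place $u\notin S_1\cup T$ with $q_u\equiv1\bmod4$, and a character $\xi$ of order $4$ that has order $4$ on $\cO_u^*$ and is unramified, with $\xi(\varpi_v)=\sqrt{-1}$, at each $v\in T$. Then $\chi\xi\in X(\pi)$. The quadratic character $\varepsilon=\xi^2$ is ramified at $u$, and $\varepsilon(\Fr_v)=-1$ for $v\in T$.

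By \eqref{Rchi} and Tchebotarev, $R_{\chi\xi}$ and $R_\chi$ have the same trace on $\ker\varepsilon$. Hence
\begin{equation}\label{twist}
R_{\chi\xi}\oplus(R_{\chi\xi}\otimes\varepsilon)\,\simeq\,R_\chi\oplus(R_\chi\otimes\varepsilon).
\end{equation}
As $R_\chi$ is unramified at $u$, inertia at $u$ acts on each irreducible constituent of $R_{\chi\xi}$ either trivially or through $\varepsilon$. So
$$
R_{\chi\xi}\simeq\rho_T\oplus(\rho_T'\otimes\varepsilon),
$$
with $\rho_T$ and $\rho'_T$ unramified at $u$. Comparing the constituents of \eqref{twist} that are unramified at $u$ gives $R_\chi\simeq\rho_T\oplus\rho_T'$. For $v\in T$, the two instances of \eqref{Rchi} now read
$$
\tr\rho_T(\Fr_v)\pm\tr\rho'_T(\Fr_v)=a_v\pm\chi(\varpi_v)^{-2}a_v^* .
$$
Therefore $\tr\rho_T(\Fr_v)=a_v$ for $v\in T$.

The fixed representation $R_\chi$ has finitely many summands up to isomorphism. Letting $T$ grow, we find a summand $\rho$ with $\tr\rho(\Fr_v)=a_v$ for all $v\notin S_1$. It is unramified outside $S_1$, and by Tchebotarev it does not depend on $\chi$. By Lemma \ref{root}, any $v\notin S(\pi)$ lies outside $S_1$ for some choice of $\chi$. So $\rho$ matches $\pi$.
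\end{proof}

Lemmas \ref{separate}, \ref{semistable} and \ref{traces} give the existence of $\rho$ and part (a) of Theorem A.

Parts (b) and (c) may be checked over a totally real extension, so by Lemma \ref{semistable} we may assume that $\pi$ is semistable. Let $\chi\in X(\pi)$. By (a) and Tchebotarev, the representation that Proposition \ref{eight} attaches to $\pi\otimes\chi$ is
\begin{equation}\label{sum}
R\,\simeq\,(\rho\otimes\chi)\oplus(\rho\otimes\chi)^\vee .
\end{equation}
Hence $0=\tr R(c)=2\chi(c)\tr\rho(c)$, which is (b). By \eqref{sum}, the four weights of $\rho$ at a real place $v$ are $\alpha_v,\alpha_v,\beta_v,\beta_v$ up to signs. Their sum is $0$, because $\det\rho=\omega$ has finite order. As $\alpha_v>\beta_v\geq0$, they must be $\alpha_v,-\alpha_v,\beta_v,-\beta_v$. This is (c).\qed

\section{Proof of Theorem B}

Let $\eta$ be a subrepresentation of $\rho$ of dimension $1$ or $2$. We first show that $\det\eta$ has finite order. By Theorem A(c) its Sen weights are integers. So it is Hodge--Tate, and comes from an algebraic Hecke character (\cite{Se}). As $F$ is totally real, that character is $|\cdot|^m$ times a character of finite order, with $m\in\Z$. Since $\pi$ is unitary and cuspidal, the eigenvalues of $A_v$ have absolute value strictly between $q_v^{-1/2}$ and $q_v^{1/2}$ (\cite{JS}). Thus $|m|<1$, and $m=0$.

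\subsection*{Constituents of dimension one}

Here we use the exterior square, as in \cite{Ra} and \cite{CaG}. Suppose that $\rho$ contains a character. After a twist of finite order, that character is trivial. Then $1$ is an eigenvalue of almost every $A_v$. For such a matrix, $1\oplus\Lambda^2A_v\oplus\det A_v$ and $A_v\oplus\Lambda^3A_v$ have the same eigenvalues. By \cite{Ki} and \cite{JS},
$$
1\boxplus\Lambda^2\pi\boxplus\omega\,\simeq\,\pi\boxplus(\pi^\vee\otimes\omega).
$$
This is impossible, because both cuspidal summands on the right have degree $4$.

\subsection*{The $(2,2)$-case}

Suppose that $\rho\simeq\eta_1\oplus\eta_2$, where $\eta_j$ has dimension $2$ and determinant $\omega_j$. The character $\gamma=\omega_1/\omega_2$ has finite order, say $m$. Since $\eta_j^\vee\simeq\eta_j\otimes\omega_j^{-1}$, we have
$$
\bigoplus_{i=0}^{m-1}\rho^\vee\otimes\gamma^i\,\simeq\,\bigoplus_{i=0}^{m-1}\rho\otimes\omega_1^{-1}\gamma^i .
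$$
By \cite{JS}, the same identity holds for $\pi$, with isobaric sums. Hence $\pi^\vee\simeq\pi\otimes\omega_1^{-1}\gamma^i$ for some $i$, and $\pi$ is essentially self-dual. This proves (a).

\subsection*{The Zariski closure}

Under the hypotheses of (b), $\rho$ is irreducible. By strong multiplicity one, it is not essentially self-dual and not induced from a quadratic extension.

Nor is it induced from a character of a quartic extension $K$. Such a character would be algebraic, with weights that are not all equal, so $K$ would contain an imaginary CM field. Let $K_0$ be the largest one. It contains $F$, and either $K_0$ or its maximal real subfield is quadratic over $F$. Then $\rho$ would be induced from that quadratic field.

Let $H$ be the Zariski closure of $\rho(\G_F)$. By Clifford theory, $H^\circ$ acts isotypically. It is contained in $\SL_4$, and it is non-trivial because $\alpha_v>0$. So it does not act by scalars. If it acted through two copies of a $2$-dimensional representation, $H$ would lie in the image of $\GL_2\times\GL_2$ under the tensor product, and $\rho$ would be essentially self-dual.

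So $H^\circ$ is an irreducible connected subgroup of $\SL_4$. It is therefore ${\rm Sym}^3\SL_2$, $\SO_4$, $\Sp_4$ or $\SL_4$. In the first three cases it preserves a bilinear form, unique up to scalars. Then $H$ preserves that form up to scalars, and $\rho$ is again essentially self-dual. Hence $H^\circ=\SL_4$.\qed

\section{Proof of Theorem C}

Choose a tower $F'/F$ of admissible extensions over which $\pi$ is semistable, and $\chi\in X(\pi_{F'})$. Put $\tau=\pi_{F'}\otimes\chi$. By Proposition \ref{theta} and statement I of section 3, almost all the numbers $t_w$ attached to $\tau$ lie in one number field.

Fix $p$, and let $\iota$ run over all the isomorphisms $\C\simeq\Qp$. The representation $R$ attached to $(\tau,\iota)$ is determined by the $\iota(t_w)$. So it takes finitely many values up to isomorphism, as does the character $\iota\circ\chi$. By \eqref{sum}, $\rho_{\pi,\iota}$ is a summand of
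$$
{\rm Ind}_{F'}^F\big(R\otimes(\iota\circ\chi)^{-1}\big).
$$
It too takes finitely many values. By Theorem A(a), the family of polynomials $\big(\det(X-A_v)\big)_{v\notin S(\pi)}$ has a finite orbit under ${\rm Aut}(\C)$. Its coefficients therefore generate a number field. A second choice of $p$ covers the unramified places above the first.\qed

\end{document}
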